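\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[T1]{fontenc}
\usepackage{geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\vd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}[1]{\widetilde{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\imm}{imm}
\DeclareMathOperator{\flex}{flex}

\title{A smooth Nash--Kuiper theorem in linear codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

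\begin{document}

\begin{abstract}
We consider the problem of approximating short maps from a compact Riemannian $n$-manifold $M$ to $\bR^q$
by isometric embeddings of class $C^\infty$.
The known results require $q > \frac12 n(n+1)$, even when $M$ is a flat cube.
We show that $q \geq m + 20n + 11$ is enough, where $m$ is the dimension of any flat manifold
in which $M$ can be smoothly and isometrically immersed.
Under the same condition, every isometric immersion of class $C^1$ is a $C^1$ limit of smooth isometric embeddings.

It follows that, for every $M$, the least dimension in which smooth isometric immersions are dense among short maps
is comparable to the least dimension in which they exist.
For flat manifolds and spherical space forms it is linear in $n$,
so that density holds far inside the range where the equations are overdetermined.
\end{abstract}

\maketitle

\section{Introduction}
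\label{sec:intro}

\subsection{Setting of the problem}
\label{ssec:setting}

Let $(M, g)$ be a smooth compact connected Riemannian manifold of dimension $n \geq 1$, possibly with boundary.
A map $\phi: M \to \bR^q$ of class $C^1$ is an \emph{isometric immersion} if
\begin{equation}
\label{eq:isom}
|\vd \phi|^2 = g,
\end{equation}
where $|\vd\phi|^2 := \sum_i (\vd \phi^i)^2$ is the induced metric.
In coordinates, \eqref{eq:isom} is a system of $s_n := \frac12 n(n+1)$ equations for $q$ unknown functions.
A map $u: M \to \bR^q$ is \emph{short} if it is $1$-Lipschitz for the Riemannian distance,
and a smooth map is \emph{strictly short} if $g - |\vd u|^2$ is positive definite.

A uniform limit of solutions of \eqref{eq:isom} is short.
Nash~\cite{Nash-54} and Kuiper~\cite{Kuiper} discovered the converse:
for $q \geq n+1$, every strictly short immersion is a uniform limit of solutions of class $C^1$.
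For smooth solutions this fails in low dimensions, because of the Gauss equation.
One is thus led to attach two integers to $(M, g)$.
We let $\imm(M)$ be the least $q$ for which \eqref{eq:isom} has a smooth solution,
and $\flex(M)$ the least $q$ for which every short map $M \to \bR^q$ is a uniform limit of smooth solutions.

For a generic metric, $\imm(M) \geq s_n$ by a count of parameters, and both integers equal $s_n + O(n)$.
Many natural metrics are not generic in this sense: we have $\imm(M) = n$ for a cube, $\imm(M) = n+1$ for a round sphere,
and $\imm(M) \leq 2n$ for a product of circles.
However, the available proofs of density of smooth solutions rely on inverting the linearisation of \eqref{eq:isom},
which is impossible for $q < s_n$. This raises two questions:
\begin{itemize}
\item Can smooth solutions be dense among short maps when $q < s_n$? What is the order of growth of $\flex([0, 1]^n)$?
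\item How large can $\flex(M)$ be in comparison with $\imm(M)$?
\end{itemize}

\subsection{Main results}
\label{ssec:results}

We answer both questions up to universal constants.
By a \emph{flat manifold} we mean a Riemannian manifold locally isometric to a Euclidean space;
it need not be complete or simply connected.
Our main result is the following, see Theorem~\ref{thm:main} for a quantitative version.

\begin{mainthm}
\label{thm:1}
Assume that $M$ has a smooth isometric immersion into a flat manifold of dimension $m$, for instance into $\bR^m$, and let
\[
q \geq m + 20n + 11.
\]
Then every short map $M \to \bR^q$ is a uniform limit of isometric embeddings of class $C^\infty$,
and every isometric immersion $M \to \bR^q$ of class $C^1$ is a limit, in the $C^1$ topology, of isometric embeddings of class $C^\infty$.
\end{mainthm}

In particular, the conclusion holds
\begin{itemize}
\item for $q \geq 21n + 11$, if $M$ is flat (a cube, a torus, any closed flat manifold),
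\item for $q \geq 21n + 12$, if $M$ is a hypersurface of $\bR^{n+1}$ or a spherical space form $\mathbb{S}^n/\Gamma$,
the latter being contained in the flat manifold $(\bR^{n+1} \setminus \{0\})/\Gamma$,
\item for $q \geq 22n + 10$, if $M$ is a compact domain of the hyperbolic space,
since a horoball is immersed in $\bR^{2n-1}$ as a generalised pseudosphere.
\end{itemize}
The first of these bounds is smaller than $s_n$ as soon as $n \geq 42$.
Combining Theorem~\ref{thm:1} with a classical obstruction, we obtain the following comparison.

\begin{mainthm}
\label{thm:2}
For every $(M, g)$ as above,
\[
\max(\imm(M), 2n) \leq \flex(M) \leq \imm(M) + 20n + 11.
\]
\end{mainthm}

The cube shows that the gap between $\imm(M)$ and $\flex(M)$ can be at least $n$, so the order of the additive term is optimal.
We do not claim that the constant $20$ is optimal, and we do not know whether $\flex([0, 1]^n) = 2n$.

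\subsection{Related works}
\label{ssec:biblio}

The existence of smooth solutions of \eqref{eq:isom} for large $q$ is due to Nash~\cite{Nash-56},
and the dimension was lowered by Gromov~\cite{Gromov-PDR} and G\"unther~\cite{Gunther}.
We refer to \cite{Gromov-17} for a survey.
The closest predecessor of Theorem~\ref{thm:1} is the following result from \cite[Section 3.1]{Gromov-PDR}.

\begin{theorem*}[Gromov]
If $q \geq \frac12(n+2)(n+3)$, then every strictly short map $M \to \bR^q$ is a uniform limit of smooth isometric embeddings.
\end{theorem*}

This theorem needs no assumption on $g$, and for a generic metric its bound is better than ours.
Theorem~\ref{thm:1} is of interest when $m$ is small compared with $s_n$.

In \cite[Theorem 1.I]{Gromov-22}, Gromov obtained an approximation theorem for flat tori in dimension $s_n + n + 1$.
In the remarks following it, he observes that dimension $4$ seems to suffice for two-dimensional tori,
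and leaves open whether the bounds can be comparably improved in general.
His Conjecture~3.A in the same paper predicts approximation for all metrics when $q \geq s_n + 1$.
These statements allow Riemannian targets and include bounds on the curvature of the approximating maps.
We consider only Euclidean targets and obtain no such bounds, but for flat tori the dimension drops from quadratic to linear.
To our knowledge, density of smooth solutions was not known for any manifold in any dimension $q < s_n$.

Below $s_n$, the results we are aware of are of two kinds.
On the one hand, convex integration gives density in $C^{1, \alpha}$ for small $\alpha$, see \cite{CDS, CHI, Inauen, Zhao};
all the exponents $\alpha < 1$ are reached in \cite{Kallen, CHIL}, but in dimension quadratic in $n$.
On the other hand, particular smooth solutions can be built for metrics with many symmetries,
a recent example being the immersion of the hyperbolic space into $\bR^{2n}$ by Guimar\~aes~\cite{Guimaraes}.

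The lower bound $\flex(M) \geq 2n$ is not new. It follows from the method of Tompkins~\cite{Tompkins},
Chern and Kuiper~\cite{Chern-Kuiper}, \^Otsuki~\cite{Otsuki} and Jacobowitz~\cite{Jacobowitz}; see \cite{VWKG} for flat balls.

Our proof also borrows several classical ideas.
Lemma~\ref{lem:almost} uses Nash's $C^1$ theorem and his device of adding a small map along a normal frame,
in the manner of \cite[Lemma 1.G]{Gromov-22}.
Folding is the basic operation in the theory of piecewise linear isometries, see Brehm~\cite{Brehm}.
The passage between distances, positive kernels and Hilbert spaces goes back to Schoenberg~\cite{Schoenberg} and Aronszajn~\cite{Aronszajn},
and the staggered boxes of Section~\ref{sec:reduction} are a variant of Lebesgue's brick covering~\cite{Lebesgue}.

\subsection{Organisation of the paper}
\label{ssec:summary}

We never linearise \eqref{eq:isom}. Instead, we introduce $k = 2n+1$ auxiliary variables $z_1, \ldots, z_k$
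and allow an error of the form $\sum_j \chi_j(z_j)\,\vd z_j^2$, with $\chi_j$ small.
At the very end, a fixed point argument identifies $z$ with the first $k$ coordinates of the map being constructed.
The error is then removed by reparametrising each of these coordinates separately.

Section~\ref{sec:switch} introduces the building block, which we call a switch.
It is an exact isometric map of the plane, made of two rounded folds, which cuts off a function at the price of an error of the allowed form.
We use a very large number of switches, but each of them is non-linear only when some $z_j$ lies in a short interval reserved for it.
Hence at most $k$ of them are non-linear at any given point, and this is the origin of the linear bound.

In Section~\ref{sec:decomposition}, we start from an almost isometric map and glue its tangent maps by means of switches.
The metric which is still missing comes from a positive kernel of finite rank, and further switches turn this kernel into globally defined functions.
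There are many of them, but they are small, and locally they span a space of dimension $m + O(n)$.

In Section~\ref{sec:reduction}, these functions are placed one by one in directions of $\bR^q$ which are locally unused.
This operation creates new functions to be placed, and a second fixed point argument closes the loop.
Appendix~\ref{sec:lower} recalls the proof of the lower bound in Theorem~\ref{thm:2}.

\subsection{Notation}
\label{ssec:notation}

Smooth means $C^\infty$. Products of $1$-forms are symmetric products,
and a relation involving $|\vd v|^2$ is a relation between quadratic forms.
We write $\|\vd v\|$ for the supremum of the operator norm of $\vd v$.
A function or a form on a factor of a product is identified with its pullback.
For two functions $v_1, v_2$ on the same set, $v_1 \otimes v_2$ is the kernel $(w, w') \mapsto v_1(w) v_2(w')$.

Throughout the paper, $k := 2n+1$. We denote by $\pi: \bR^q \to \bR^k$ the projection on the first $k$ coordinates,
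and by $\pi^\perp: \bR^q \to \bR^{q-k}$ the projection on the other ones.
A \emph{box} is a product of $k$ intervals, and $Q(c, r) := \{z \in \bR^k : \max_j |z_j - c_j| \leq r\}$ is the cube of centre $c$ and radius $r$.

\section{Switches and almost isometric maps}
\label{sec:switch}

\subsection{Definition of the switch}

\begin{lemma}
\label{lem:switch}
For every $a > 0$ there exist smooth maps $\kappa^a: \bR^2 \to \bR$ and $\Gamma^a: \bR^2 \to \bR^3$ of the variables $(s, t)$ such that
\begin{gather}
\label{eq:switch-1}
\vd s^2 + \tfrac12 \vd t^2 = (\vd \kappa^a)^2 + (\vd s - \vd\kappa^a)^2 + |\vd \Gamma^a|^2, \\
\label{eq:switch-2}
\kappa^a(0, t) = 0, \qquad 0 \leq \partial_s \kappa^a \leq 1,
\end{gather}
and, whenever $|s| \leq a$ and $|t| \geq 3a$,
\begin{equation}
\label{eq:switch-3}
\kappa^a(s, t) = \begin{cases} s & \text{if } t \leq -3a, \\ 0 & \text{if } t \geq 3a, \end{cases}
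\qquad \Gamma^a(s, t) = \big(|t|/\sqrt2, 0, 0\big).
\end{equation}
\end{lemma}

\begin{proof}
By scaling, we can take $a = 1$.
Let $\theta: \bR \to \bR$ be a smooth function such that $\theta(\tau) = 0$ for $\tau \geq 1$,
$\theta(-\tau) = \pi - \theta(\tau)$ and $\int_0^1 \sin\theta = 0$.
The plane curve $(c_1, c_2)(\tau) := (1, 0) + \int_1^\tau (\cos\theta, \sin\theta)$ has unit speed, $c_1$ is even and $c_2$ is odd.
Hence the curve equals $(|\tau|, 0)$ for $|\tau| \geq 1$.
With $\lambda := (t+s)/\sqrt2$ and $\mu := (t-s)/\sqrt2$, we set
\[
\kappa := \frac s2 + \frac{c_1(\mu) - c_1(\lambda)}{2\sqrt2}, \qquad
\Gamma := \Big(\frac{c_1(\lambda) + c_1(\mu)}{2}, \frac{c_2(\lambda)}{\sqrt2}, \frac{c_2(\mu)}{\sqrt2}\Big).
\]
The right hand side of \eqref{eq:switch-1} equals $\frac12 \vd s^2 + \frac12(\vd\lambda^2 + \vd\mu^2) = \vd s^2 + \frac12 \vd t^2$.
We have $\kappa(0, t) = 0$ and $\partial_s\kappa = \frac12 - \frac14(c_1'(\lambda) + c_1'(\mu)) \in [0, 1]$.
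Finally, if $|s| \leq 1$ and $|t| \geq 3$, then $\lambda$ and $\mu$ have the sign of $t$ and modulus larger than $1$, which gives \eqref{eq:switch-3}.
\end{proof}

By \eqref{eq:switch-2}, the number $\kappa^a(s, t)$ always lies between $0$ and $s$.

\subsection{An almost isometric map at small scales}
\label{ssec:almost}

Until the end of Section~\ref{sec:reduction}, $E$ is a flat manifold of dimension $m$ without boundary,
$F: M \to E$ is a smooth isometric immersion, and
\begin{equation}
\label{eq:q}
q \geq m + 20n + 11 = m + 10k + 1.
\end{equation}
We fix a smooth strictly short map $u: M \to \bR^q$ such that $\pi u$ is an embedding and $\pi^\perp u$ is an immersion.
By compactness, there is $C_0 \geq 1$ such that
\begin{equation}
\label{eq:colip}
\dist(p, p') \leq C_0 |\pi u(p) - \pi u(p')|, \qquad \text{for all } p, p' \in M.
\end{equation}
The letter $C$ and the symbol $O(\cdot)$ refer to constants which depend only on $n, m, q$ and $C_0$.
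The parameter $\eps > 0$ is always taken sufficiently small.

\begin{lemma}
\label{lem:almost}
There exist a smooth map $f: M \to \bR^q$ and a smooth family of linear maps $L_p: T_{F(p)}E \to \bR^q$ such that
\begin{gather}
\label{eq:almost-1}
\pi f = \pi u, \qquad |f - u| \leq \eps, \qquad |\vd(f - u)|^2 \leq g - |\vd u|^2, \\
\label{eq:almost-2}
L \circ \vd F = \vd f, \qquad \|L^* L - (1 - \eps^4)\,\mathrm{Id}\| \leq \eps^5.
\end{gather}
\end{lemma}

\begin{proof}
By transversality, a vector bundle of rank $r$ over $M$ embeds in any vector bundle of rank at least $r + n$.
If the bundles are Euclidean, the polar decomposition makes the embedding isometric.
The normal bundle of $\pi^\perp u$ has rank $q - k - n \geq k + n$,
so there is a smooth family of linear isometric maps $\nu_p: \bR^k \to \{0\} \times \bR^{q-k}$ with image orthogonal to $\vd u(T_pM)$.

The form $g' := (1 - \eps^4)g - |\vd u|^2$ is a Riemannian metric.
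By Nash's theorem~\cite{Nash-54}, every compact Riemannian $n$-manifold has a $C^1$ isometric embedding into an arbitrarily small ball of $\bR^{2n+1}$
(if there is a boundary, extend the metric to the double).
After smoothing, we get a smooth $v: M \to \bR^k$ such that $v$ and $|\vd v|^2 - g'$ are as small as we wish.
Let $f := u + \nu v$. Then $\vd f = \vd u + \nu\,\vd v + (\vd\nu) v$, the first two terms are orthogonal, and the last one is as small as we wish.
Thus $|\vd f|^2$ is arbitrarily close to $(1 - \eps^4)g$ and $|\vd(f-u)|^2$ is arbitrarily close to $g'$, which gives \eqref{eq:almost-1}.

On the image of $\vd F$, we define $L$ by $L \circ \vd F = \vd f$.
On the normal bundle of $F$, we let $L$ be $\sqrt{1 - \eps^4}$ times an isometric embedding into the normal bundle of $f$,
which exists because $q - n \geq (m - n) + n$.
\end{proof}

We set
\[
H := 20 \cdot 5^k, \qquad R_0 := 100\,k H C_0,
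\]
and we magnify the picture: the metrics of $M$ and $E$ are multiplied by $R^2$, and the maps $u$ and $f$ by $R$, where $R \geq 1$ is large depending on $\eps$ and $f$.
We keep the same letters for the magnified objects, and return to the original scale only in Section~\ref{ssec:proof}.
Both \eqref{eq:colip} and \eqref{eq:almost-2} are unchanged, and we still have $\pi f = \pi u$.

If $R$ is large enough, then for every $o \in M$ the ball of centre $F(o)$ and radius $2R_0$ in $E$ is a Euclidean ball.
We identify it isometrically with a ball of $\bR^m$ centred at the origin.
The restriction of $F$ to the ball $B(o, R_0) \subset M$ then becomes a map
\[
\xi_o: B(o, R_0) \to \bR^m, \qquad \xi_o(o) = 0, \qquad |\vd\xi_o|^2 = g.
\]
Two such maps with nearby centres differ by a Euclidean motion.
Increasing $R$, we also have $\|L_p - L_o\| \leq \eps^5$ in this chart for all $p \in B(o, R_0)$. Hence the \emph{tangent map}
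\[
y_o := f(o) + L_o \xi_o
\]
satisfies
\begin{equation}
\label{eq:tangent}
|y_o - f| + \|\vd(y_o - f)\| \leq C\eps^5 \qquad \text{on } B(o, R_0).
\end{equation}

We will work on the manifold
\[
\Omega := \{w = (p, z) \in M \times \bR^k : |z - \pi u(p)| < 1\},
\]
with the product metric. For $S \subset \bR^k$ we write $\Omega(S) := \{(p, z) \in \Omega : z \in S\}$.
By \eqref{eq:colip}, if $S$ is a cube of radius $12H$, then the projection of $\Omega(S)$ on $M$ has diameter less than $\frac12 R_0$.
This ensures that all the maps $\xi_o$ used below are defined where we need them.

\subsection{Stages}
\label{ssec:stages}

The switches of Section~\ref{sec:decomposition} are organised in \emph{stages} $\iota = 1, \ldots, J_1 + J_2$, where
\begin{equation}
\label{eq:numbers}
J_1 := (2^k - 1)5^k(q+1), \qquad N := m + 1 + J_1(8H+1)^k, \qquad J_2 := 5^k N.
\end{equation}
The cosets of $5\bZ^k$ in $\bZ^k$ are called \emph{classes} and are numbered from $1$ to $5^k$.
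Each stage will be given a class. We also fix pairwise distinct numbers $r_\iota \in (1, \frac32)$.
If the class of $\iota$ is $c + 5\bZ^k$, then the points of $c_j \pm r_\iota + 5\bZ$ are the \emph{walls} of $\iota$ on the $j$-th axis.
Distinct stages have no common wall.

The closed interval of radius $\omega$ centred at a wall is called a \emph{zone}.
The number $\omega > 0$ depends only on $n, m, q$ and will be fixed in Section~\ref{ssec:bricks}.
For now, we only require that the zones on each axis be pairwise disjoint and that $\omega < r_\iota - 1$ for all $\iota$.

\begin{definition}
A box $I = I_1 \times \dots \times I_k$ is \emph{narrow} if, for every $j$, the interval $I_j$ meets at most one zone of the stages on the $j$-th axis.
\end{definition}

The sides of a narrow box have length at most $5$.

Consider a stage $\iota$ of class $c + 5\bZ^k$. Let $\sigma_{\iota, j} = \sigma_{\iota, j}(z_j) \in [0, 1]$ be a smooth $5$-periodic function,
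equal to $0$ if $\dist(z_j, c_j + 5\bZ) \leq r_\iota - \omega$ and to $1$ if $\dist(z_j, c_j + 5\bZ) \geq r_\iota + \omega$. We set
\[
a := 2\eps, \qquad S_\iota := \sum_{j=1}^k \sigma_{\iota, j}, \qquad t_\iota := a(6S_\iota - 3).
\]
A \emph{switch} of the stage is a pair $\gamma = (\iota, c)$, where the \emph{centre} $c$ belongs to the class of $\iota$.
The corresponding cubes $Q(c, 2)$ are disjoint. We have $t_\iota = -3a$ on each $Q(c, 1)$,
and $t_\iota \geq 3a$ outside of the cubes $Q(c, r_\iota + \omega)$.

Suppose that each switch $\gamma = (\iota, c)$ is given an \emph{input}, that is a smooth function $s_\gamma$ on $\Omega(Q(c, 2))$ with $|s_\gamma| \leq a$.
Its \emph{output} is the function $\kappa_\gamma$ equal to $\kappa^a(s_\gamma, t_\iota)$ on $\Omega(Q(c, 2))$ and to $0$ on the rest of $\Omega$.
We let $\Gamma_\iota$ be equal to $\Gamma^a(s_\gamma, t_\iota)$ on each $\Omega(Q(c, 2))$ and to $(t_\iota/\sqrt2, 0, 0)$ elsewhere.
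By \eqref{eq:switch-3}, $\kappa_\gamma$ and $\Gamma_\iota$ are smooth on $\Omega$.
The \emph{waste} of the stage is
\[
W_\iota := \Big(\Gamma_\iota,\ a\sqrt{18k}\,\big(\sigma_{\iota, j} - S_\iota/k\big)_{j=1}^k\Big): \Omega \to \bR^{k+3}.
\]

\begin{lemma}
\label{lem:stage}
The outputs and the waste of a stage $\iota$ have the following properties.
\begin{enumerate}[(i)]
\item \label{it:stage-1}
If $\gamma = (\iota, c)$, then $\kappa_\gamma = s_\gamma$ on $\Omega(Q(c, 1))$, and $\kappa_\gamma$ lies between $0$ and $s_\gamma$ on $\Omega(Q(c, 2))$.
\item \label{it:stage-2}
We have $|W_\iota| \leq C\eps$ and, summing over the switches of the stage,
\begin{equation}
\label{eq:stage}
|\vd W_\iota|^2 + 2\sum_\gamma \vd\kappa_\gamma(\vd\kappa_\gamma - \vd s_\gamma) = 18ka^2 \sum_{j=1}^k \sigma_{\iota, j}'(z_j)^2\,\vd z_j^2.
\end{equation}
\item \label{it:stage-3}
Let $I$ be a narrow box whose sides meet $l$ zones of $\iota$.
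If $l = 0$, then on $\Omega(I)$ the waste is constant and all the outputs vanish,
except possibly for one switch $\gamma = (\iota, c)$ such that $I \subset Q(c, 2)$ and $\kappa_\gamma = s_\gamma$.
If $l \geq 1$, then on $\Omega(I)$ the outputs and the components of the waste are linear combinations of the constant $1$ and of $l + 4$ functions.
\end{enumerate}
\end{lemma}

\begin{proof}
Property \ref{it:stage-1} follows from \eqref{eq:switch-2} and \eqref{eq:switch-3}.
The bound on $W_\iota$ holds because $|t_\iota| \leq Ca$ and $\Gamma^a$ is $1$-Lipschitz.
By \eqref{eq:switch-1}, we have on all of $\Omega$
\[
|\vd\Gamma_\iota|^2 + 2\sum_\gamma \vd\kappa_\gamma(\vd\kappa_\gamma - \vd s_\gamma) = \tfrac12 \vd t_\iota^2 = 18a^2\,\vd S_\iota^2,
\]
and \eqref{eq:stage} follows from $\sum_j (\vd\sigma_{\iota, j} - \vd S_\iota/k)^2 = \sum_j \vd\sigma_{\iota, j}^2 - \vd S_\iota^2/k$.

If $I_j$ meets no zone of $\iota$, then $\sigma_{\iota, j}$ is identically $0$ or identically $1$ on $I_j$.
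Thus for $l = 0$ the function $S_\iota$ is a constant integer on $I$.
If it vanishes, then $I$ lies in one cube $Q(c, r_\iota)$ and $t_\iota = -3a$; otherwise $t_\iota \geq 3a$. In both cases \eqref{eq:switch-3} applies.
If $l \geq 1$, then $I$, being narrow, meets at most one of the cubes $Q(c, r_\iota + \omega)$.
It suffices to take the corresponding output, the three components of $\Gamma_\iota$, and the $l$ functions $\sigma_{\iota, j}$ whose zones are met.
\end{proof}

\section{Decomposition of the metric}
\label{sec:decomposition}

In this section we prove the following result.

\begin{proposition}
\label{prop:decomposition}
Let $B := J_2 + (k+3)(J_1 + J_2)$. There exist smooth maps $y: \Omega \to \bR^q$, $G: \Omega \to \bR^B$
and smooth functions $\chi_j^0: \bR \to [0, C\eps^2]$ such that
\begin{gather}
\label{eq:decomposition}
|\vd y|^2 + |\vd G|^2 = g + \sum_{j=1}^k \chi_j^0(z_j)\,\vd z_j^2, \\
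\label{eq:decomposition-bounds}
|G| + |y - f| + \|\vd(y - f)\| \leq C\eps.
\end{gather}
Moreover, if $I$ is a narrow box whose sides meet $l$ zones, then the constants and the components of $y$ and $G$
span a space of functions on $\Omega(I)$ of dimension at most $m + 1 + 5l$.
\end{proposition}

The first $J_1$ stages, called the \emph{gluing stages}, produce $y$.
The other $J_2$ stages, called the \emph{extraction stages}, take care of the remaining part of the metric.

\subsection{The defect of a tangent map}

Together with $y$, we have to construct a scalar function $b$, whose role is to make a certain kernel small.
For a pair $Y = (y, b)$ with values in $\bR^q \times \bR$, defined on a part of $\Omega$ where some $\xi_o$ is defined, we set
\begin{equation}
\label{eq:KY}
K[Y](w, w') := b(w) + b(w') - y(w) \cdot y(w') - \tfrac12 |\xi_o(w) - \xi_o(w')|^2.
\end{equation}
The last term does not depend on $o$. We complete the tangent map $y_o$ to a pair $Y_o = (y_o, b_o)$ by
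\[
b_o := \tfrac12\eps^2 + \tfrac12|\xi_o|^2 + f(o) \cdot y_o - \tfrac12|f(o)|^2,
\]
and we introduce the functions
\[
e_0^o := \eps, \qquad e_i^o := \eps^2 \xi_o^i \quad (1 \leq i \leq m).
\]
Expanding \eqref{eq:KY} and using \eqref{eq:almost-2}, we find
\begin{equation}
\label{eq:KYo}
\begin{aligned}
K[Y_o](w, w') &= \eps^2 + \xi_o(w) \cdot (\mathrm{Id} - L_o^*L_o)\xi_o(w'), \quad \text{that is} \\
K[Y_o] &= e_0^o \otimes e_0^o + \sum_{i, j = 1}^m (\delta_{ij} + O(\eps))\, e_i^o \otimes e_j^o.
\end{aligned}
\end{equation}
Here and below, the coefficients written as $O(\cdot)$ in linear combinations of functions or kernels are \emph{constants}.
We equip $\bR^q \times \bR$ with the inner product $\langle\cdot, \cdot\rangle_o$ whose norm is
\[
|(v, \beta)|_o^2 := \eps^{-4}|v|^2 + \eps^{-2}(\beta - f(o) \cdot v)^2.
\]

\begin{lemma}
\label{lem:compare}
Let $\dist(o, o') < \frac12 R_0$. Then $|\cdot|_{o'} \leq C|\cdot|_o$, and on $B(o, \frac12 R_0)$ we have $e_i^{o'} = \sum_{j=0}^m O(1) e_j^o$ and
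\[
Y_{o'} - Y_o = \sum_{i=0}^m e_i^o\, V_i, \qquad \text{where } V_i \in \bR^q \times \bR, \quad |V_i|_o \leq C\eps.
\]
\end{lemma}

\begin{proof}
Let $\xi := \xi_o$, $\Delta := \xi(o')$ and $\Delta_f := f(o') - f(o)$. These two vectors are bounded by $R_0$,
and after a rotation of the chart at $o'$ we have $\xi_{o'} = \xi - \Delta$. The first two claims follow.

By \eqref{eq:tangent}, $\Delta_f = L_o\Delta + O(\eps^5)$. Hence
\[
y_{o'} - y_o = (\Delta_f - L_{o'}\Delta) + (L_{o'} - L_o)\xi
\]
is an affine function of $\xi$ with coefficients $O(\eps^5)$. Next,
\[
b_{o'} - b_o - f(o) \cdot (y_{o'} - y_o) = -\Delta \cdot \xi + \tfrac12|\Delta|^2 + \Delta_f \cdot (y_{o'} - f(o)) - \tfrac12|\Delta_f|^2.
\]
Up to an affine function of $\xi$ with coefficients $O(\eps^5)$, the right hand side equals
$-\Delta \cdot (\mathrm{Id} - L_o^*L_o)(\xi - \frac12\Delta)$, whose coefficients are $O(\eps^4)$.
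Thus $Y_{o'} - Y_o$ is an affine function of $\xi$ whose coefficients have norm $|\cdot|_o$ at most $C\eps^3$.
Expressing it in terms of the $e_i^o$ costs a factor of at most $\eps^{-2}$.
\end{proof}

\subsection{Gluing the tangent maps}
\label{ssec:gluing}

Let $X$ be the set of $x \in H\bZ^k$ such that $\Omega(Q(x, H)) \neq \emptyset$.
For each $x \in X$ we choose a point $o_x$ in the projection of $\Omega(Q(x, H))$ on $M$,
and a basis $(V_{x, \mu})_{\mu=0}^q$ of $\bR^q \times \bR$ orthonormal for $\langle\cdot, \cdot\rangle_{o_x}$.
The \emph{colour} of $x$ is the residue of $x/H$ modulo $2\bZ^k$, and colours are numbered from $1$ to $2^k$.
Let $H_i := H - 5i$, so that $H_i \geq \frac34 H$ for all $i \leq 2^k$.

We attach to each $x$ a pair $Y^x$ defined on $\Omega(Q(x, 10H))$. Initially $Y^x := Y_{o_x}$, and the gluing stages modify these pairs.
These stages correspond, in the lexicographic order, to the triples formed by a colour $i \in \{2, \ldots, 2^k\}$, a class, and an index $\mu \in \{0, \ldots, q\}$.
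We give them the decreasing weights $A_\iota := \Lambda^{J_1 + 1 - \iota}$, where $\Lambda \geq 1$ is a constant chosen in Lemma~\ref{lem:positive}.

Fix a colour $i \geq 2$. If, for a given $c \in \bZ^k$, there exist $x$ of colour $i$ and $x'$ of smaller colour such that
\[
\Omega\big(Q(c, 1) \cap Q(x, H_i) \cap Q(x', H_i)\big) \neq \emptyset,
\]
we choose one such pair and say that $c$ is \emph{assigned} to $(x, x')$.
The point $x$ is determined by $c$, since distinct points of the same colour differ by at least $2H$ in some coordinate. We also have
\begin{equation}
\label{eq:inside}
Q(c, 2) \subset Q(x', H_{i-1}).
\end{equation}
Let $\iota$ be a stage of colour $i$ and index $\mu$, and let $\gamma = (\iota, c)$. If $c$ is not assigned, we set $s_\gamma := 0$.
If $c$ is assigned to $(x, x')$, we set $A_\gamma := A_\iota$, $V_\gamma := V_{x, \mu}$ and
\begin{equation}
\label{eq:gluing-input}
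s_\gamma := A_\gamma \langle Y^{x'} - Y^x, V_\gamma\rangle_{o_x},
\end{equation}
where the pairs are taken at the beginning of the stage. At the end of the stage, each such $\gamma$ adds $A_\gamma^{-1}\kappa_\gamma V_\gamma$ to $Y^x$.
Note that \eqref{eq:gluing-input} defines $s_\gamma$ on the whole set $\Omega(Q(c, 8H))$.

At any time, $Y^x$ has the form
\begin{equation}
\label{eq:Yx}
Y^x = Y_{o_x} + \sum_\gamma A_\gamma^{-1}\kappa_\gamma V_\gamma,
\end{equation}
where the switches in the sum have their centres in $Q(x, H)$. By Lemma~\ref{lem:compare}, it follows that
\begin{equation}
\label{eq:input-expansion}
s_\gamma = \sum_{j=0}^m O(\Lambda^{J_1}\eps)\, e_j^{o_x} + \sum_{\gamma'} O(\Lambda^{-1})\,\kappa_{\gamma'} \qquad \text{on } \Omega(Q(c, 8H)),
\end{equation}
where $\gamma'$ runs over switches of earlier stages with centres in $Q(c, 2H)$, and the implicit constants do not depend on $\Lambda$.
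We have $|e_j^{o_x}| + \|\vd e_j^{o_x}\| \leq C\eps$ and $\|\vd t_\iota\| \leq C\eps$.
Using Lemma~\ref{lem:stage}\ref{it:stage-1} and the fact that $\kappa^a$ is $1$-Lipschitz, we get by induction on the stage
\begin{equation}
\label{eq:gluing-bounds}
|s_\gamma| + |\kappa_\gamma| \leq C_\Lambda\eps^2, \qquad \|\vd s_\gamma\| + \|\vd\kappa_\gamma\| \leq C_\Lambda\eps,
\end{equation}
with $C_\Lambda$ depending also on $\Lambda$. In particular $|s_\gamma| \leq a$ for small $\eps$, so the inputs are admissible at every step of the induction.

\begin{lemma}
\label{lem:agree}
After the stages of colour $i$, we have $Y^x = Y^{x''}$ on $\Omega(Q(x, H_i) \cap Q(x'', H_i))$ for all $x, x''$ of colour at most $i$.
\end{lemma}

\begin{proof}
We use induction on $i$. Cubes $Q(x, H_i)$ of the same colour are disjoint, which settles the case $i = 1$.
The stages of colour $i$ do not modify the pairs of smaller colour,
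so we can assume that $x$ has colour $i$ and $x''$ has a smaller colour.
Let $w = (p, z)$ belong to the set in the statement.
If $z \in Q(c, 2)$ and $c$ is assigned to a pair of the form $(x, x')$, then \eqref{eq:inside} and the induction hypothesis give
\begin{equation}
\label{eq:same-target}
Y^{x'}(w) = Y^{x''}(w).
\end{equation}
Choose $c$ such that $z \in Q(c, 1)$. It is assigned to a pair of this form, and its switches satisfy $\kappa_\gamma(w) = s_\gamma(w)$.
Hence the $q+1$ consecutive stages of colour $i$ and of the class of $c$ annihilate, one after the other,
the components of $Y^{x''}(w) - Y^x(w)$ in the basis $(V_{x, \mu})_\mu$.
By \eqref{eq:same-target}, every later switch which could modify $Y^x(w)$ has input $0$ at $w$, hence output $0$.
\end{proof}

We can therefore define a smooth pair $Y = (y, b)$ on $\Omega$ by letting $Y$ be the final value of $Y^x$ on $\Omega(Q(x, \frac34H))$.
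If $w$ and $w'$ belong to a common set $\Omega(Q(x, \frac34H))$, we define $K(w, w')$ by
\begin{equation}
\label{eq:K}
K := K[Y] + \sum_\gamma \big(2\kappa_\gamma \otimes \kappa_\gamma - \kappa_\gamma \otimes s_\gamma - s_\gamma \otimes \kappa_\gamma\big),
\end{equation}
where $\gamma$ runs over the gluing switches with centres in $Q(x, H)$.
The outputs of the other switches vanish at $w$ and $w'$, so the value $K(w, w')$ does not depend on $x$.
Every cube of radius at most $\frac14H$ is contained in some $Q(x, \frac34H)$.

\begin{lemma}
\label{lem:positive}
One can choose $\Lambda$, depending only on $n, m, q$ and $C_0$, so that the following holds for small $\eps$.
For every cube $P$ of radius at most $\frac14H$, the kernel $K$ is positive semi-definite on $\Omega(P)$ and has rank at most $N$.
Moreover, $K(w, w) \leq a^2$ for all $w \in \Omega$.
\end{lemma}

\begin{proof}
Let $P \subset Q(x, \frac34H)$ with $x \in X$, and let $o := o_x$.
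Consider the list formed by $e_0^o, \ldots, e_m^o$ and by the outputs of the gluing switches with centres in $Q(x, 4H)$.
By \eqref{eq:numbers}, it has at most $N$ terms.
We write $K$ as a linear combination of tensor products of functions from the list (their linear independence is not needed).

Let $(v, \beta) := Y - Y_o$. By \eqref{eq:KY},
\begin{align*}
(K[Y] - K[Y_o])(w, w') &= (\beta - f(o) \cdot v)(w) + (\beta - f(o) \cdot v)(w') \\
&\quad - L_o\xi_o(w) \cdot v(w') - v(w) \cdot L_o\xi_o(w') - v(w) \cdot v(w').
\end{align*}
In \eqref{eq:Yx} we have $|V_\gamma|_o = 1$ and $A_\gamma \geq \Lambda$. Thus
\[
v = \sum_\gamma O(\eps^2\Lambda^{-1})\,\kappa_\gamma, \qquad \beta - f(o) \cdot v = \sum_\gamma O(\eps\Lambda^{-1})\,\kappa_\gamma.
\]
It follows that $K[Y] - K[Y_o]$ is a combination of the kernels $e_j^o \otimes \kappa_\gamma$, $\kappa_\gamma \otimes e_j^o$
and $\kappa_\gamma \otimes \kappa_{\gamma'}$, with coefficients $O(\Lambda^{-1})$.
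By \eqref{eq:input-expansion} and Lemma~\ref{lem:compare}, the same is true for $\sum_\gamma(\kappa_\gamma \otimes s_\gamma + s_\gamma \otimes \kappa_\gamma)$,
with coefficients $O(\Lambda^{-1} + \Lambda^{J_1}\eps)$.
The sum $\sum_\gamma 2\kappa_\gamma \otimes \kappa_\gamma$ can be extended to all the outputs in the list, since the additional ones vanish on $\Omega(P)$.

Together with \eqref{eq:KYo}, this shows that $K$ is represented by a symmetric matrix of size at most $N$,
which differs from $\mathrm{diag}(1, \ldots, 1, 2, \ldots, 2)$ by $O(\Lambda^{-1} + \Lambda^{J_1}\eps)$.
Such a matrix is positive definite if we first take $\Lambda$ large and then $\eps$ small.
Finally, the coefficient of $e_0^o \otimes e_0^o$ equals $1$, and all the other functions in the list are $O(\eps^2)$ by \eqref{eq:gluing-bounds}.
Hence $K(w, w) \leq \eps^2 + C\eps^3 \leq a^2$.
\end{proof}

From now on, $\Lambda$ is fixed.

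\subsection{Extraction of the remaining metric}
\label{ssec:extraction}

For a cube $P$ of radius at most $\frac14H$, let $\cH(P)$ be the Euclidean space spanned by vectors $K_w$, $w \in \Omega(P)$,
with the inner products $\langle K_w, K_{w'}\rangle = K(w, w')$.
By Lemma~\ref{lem:positive}, this space exists and $\dim\cH(P) \leq N$.
If $P \subset P'$, we regard $\cH(P)$ as a subspace of $\cH(P')$; these inclusions are compatible with each other.
The map $w \mapsto K_w$ is smooth over the interior of $P$, since its inner products with a spanning family are smooth.
The metric it induces is the mixed second derivative of $K$ on the diagonal, so \eqref{eq:KY} and \eqref{eq:K} give
\begin{equation}
\label{eq:dK}
|\vd K_w|^2 = g - |\vd y|^2 + 2\sum_{\gamma\ \mathrm{gluing}} \vd\kappa_\gamma(\vd\kappa_\gamma - \vd s_\gamma).
\end{equation}

If $c \in \bZ^k$ belongs to the class number $i$, we set $P_c := Q(c, 4i)$. Note that $4i + 2 \leq \frac14H$.
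The radii are chosen so that
\begin{equation}
\label{eq:nested}
P_{c'} \subset P_c \quad \text{if } Q(c', 2) \cap Q(c, 2) \neq \emptyset \text{ and the class number of $c'$ is at most $i$}.
\end{equation}
Let $\varphi_{c, 1}, \ldots, \varphi_{c, N}$ be an orthonormal basis of $\cH(P_c)$, completed by zero vectors if necessary.
The extraction stages correspond, in the lexicographic order, to the pairs formed by a class and an index $\mu \in \{1, \ldots, N\}$.
For a switch $\gamma = (\iota, c)$ of a stage of index $\mu$, we set $\varphi_\gamma := \varphi_{c, \mu}$ and
\begin{equation}
\label{eq:extraction-input}
s_\gamma(w) := \Big\langle K_w - \sum_{\gamma'}\kappa_{\gamma'}(w)\varphi_{\gamma'},\ \varphi_\gamma\Big\rangle, \qquad w \in \Omega(Q(c, 2)).
\end{equation}
Here $\gamma'$ runs over the switches of the earlier extraction stages whose centres $c'$ satisfy $Q(c', 2) \cap Q(c, 2) \neq \emptyset$.
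By \eqref{eq:nested}, all the vectors in \eqref{eq:extraction-input} belong to $\cH(P_c)$.

\begin{lemma}
\label{lem:extraction}
The inputs \eqref{eq:extraction-input} satisfy $|s_\gamma| \leq a$, and
\begin{equation}
\label{eq:extraction}
|\vd K_w|^2 = \sum_{\gamma\ \mathrm{extraction}} \big(\vd\kappa_\gamma^2 - 2\,\vd\kappa_\gamma(\vd\kappa_\gamma - \vd s_\gamma)\big).
\end{equation}
\end{lemma}

\begin{proof}
Fix $w = (p, z)$ and let $\gamma_1, \ldots, \gamma_r$ be the extraction switches such that $z \in Q(c, 2)$, in the order of the stages.
All their cubes $P_c$ lie in $Q(z, \frac14H)$. In the space $\cH(Q(z, \frac14H))$, consider the vectors
\[
\zeta_0 := K_w, \qquad \zeta_j := \zeta_{j-1} - \kappa_{\gamma_j}(w)\varphi_{\gamma_j}.
\]
We have $s_{\gamma_j} = \langle\zeta_{j-1}, \varphi_{\gamma_j}\rangle$.
Thus the $j$-th step replaces one orthonormal coordinate $s_{\gamma_j}$ of the vector by $s_{\gamma_j} - \kappa_{\gamma_j}$
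(or does nothing, if $\varphi_{\gamma_j} = 0$).
By Lemma~\ref{lem:stage}\ref{it:stage-1}, the norm does not increase.
By induction and Lemma~\ref{lem:positive}, we get $|s_{\gamma_j}| \leq |\zeta_0| \leq a$.

Let $c$ be such that $z \in Q(c, 1)$. When the first switch with centre $c$ is reached, the current vector belongs to $\cH(P_c)$, by \eqref{eq:nested}.
The $N$ switches with centre $c$ satisfy $\kappa_\gamma(w) = s_\gamma(w)$, so they reduce this vector to $0$.
All the later inputs, hence all the later outputs, vanish at $w$. We conclude that $\zeta_r = 0$.

Now let $w$ vary in a small neighbourhood of a point $(p_0, z_0)$.
Only the switches for which $z_0$ is interior to $Q(c, 2)$ can have a non-zero output there.
Keeping only these, we see the $\zeta_j$ as smooth maps with values in the fixed space $\cH(Q(z_0, \frac14H))$, and the last one vanishes identically. Since
\[
|\vd\zeta_{j-1}|^2 - |\vd\zeta_j|^2 = \vd s_{\gamma_j}^2 - (\vd s_{\gamma_j} - \vd\kappa_{\gamma_j})^2
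= \vd\kappa_{\gamma_j}^2 - 2\,\vd\kappa_{\gamma_j}(\vd\kappa_{\gamma_j} - \vd s_{\gamma_j}),
\]
summation over $j$ gives \eqref{eq:extraction}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decomposition}]
We let $G$ consist of the wastes $W_\iota$ of all the stages and, for each extraction stage, of the sum of its outputs.
The outputs of one stage have disjoint supports, so
\[
|\vd G|^2 = \sum_\iota|\vd W_\iota|^2 + \sum_{\gamma\ \mathrm{extraction}}\vd\kappa_\gamma^2.
\]
Comparing \eqref{eq:dK} with \eqref{eq:extraction}, we obtain
\[
|\vd y|^2 + |\vd G|^2 = g + \sum_\iota|\vd W_\iota|^2 + 2\sum_{\text{all }\gamma}\vd\kappa_\gamma(\vd\kappa_\gamma - \vd s_\gamma).
\]
By \eqref{eq:stage}, this is \eqref{eq:decomposition} with $\chi_j^0 := 18ka^2\sum_\iota(\sigma_{\iota, j}')^2$.
The bound on $G$ follows from Lemma~\ref{lem:stage},
and the bounds on $y - f$ from \eqref{eq:tangent}, \eqref{eq:Yx} and \eqref{eq:gluing-bounds}.

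Let $I$ be a narrow box with $\Omega(I) \neq \emptyset$, and let $\xi$ be one of the maps $\xi_o$ defined on $\Omega(I)$.
We start from the space $\cV$ of affine functions of $\xi$ on $\Omega(I)$, and go through the stages in order.
If the sides of $I$ meet $l_\iota \geq 1$ zones of the stage $\iota$, we add to $\cV$ the $l_\iota + 4 \leq 5l_\iota$ functions
given by Lemma~\ref{lem:stage}\ref{it:stage-3}. At the end, $\dim\cV \leq m + 1 + 5l$.

We claim that after each stage, $\cV$ contains the outputs and the waste of this stage.
By Lemma~\ref{lem:stage}\ref{it:stage-3}, it suffices to check that $s_\gamma$ belongs to the current space $\cV$ whenever $\gamma = (\iota, c)$ and $I \subset Q(c, 2)$.
For a gluing stage, this follows from \eqref{eq:input-expansion}.
After the gluing stages, $\cV$ contains the components of $y$ and the function $b - \frac12|\xi|^2$, by \eqref{eq:Yx}.
It also contains all the functions $\kappa_\gamma$ and $s_\gamma$ appearing in \eqref{eq:K}.
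Hence $K(\cdot, w') \in \cV$ whenever $I \subset Q(c, 2)$ and $w' \in \Omega(P_c)$.
Since $\varphi_\gamma$ is a linear combination of such vectors $K_{w'}$, the input \eqref{eq:extraction-input} belongs to $\cV$ as well.
This proves the claim, and so $\cV$ contains the components of $y$ and $G$.
\end{proof}

\section{Reduction of the dimension}
\label{sec:reduction}

\subsection{Bricks}
\label{ssec:bricks}

By \eqref{eq:decomposition-bounds}, we can fix $a' = C\eps$ such that $|G| \leq a'$.
We introduce $4k$ further variables $r = (r_1, \ldots, r_{4k})$ and set
\[
\wt\Omega := \Omega \times (-5a', 5a')^{4k}, \qquad \wt\Omega(S) := \Omega(S) \times (-5a', 5a')^{4k}.
\]
Let $D_1, \ldots, D_{B'}$, where $B' := B + 100k$, be the list formed by the components of $G$ and by $25$ copies of each function $\frac15 r_i$. Then
\begin{equation}
\label{eq:data}
|D_\alpha| \leq a', \qquad \sum_{\alpha=1}^{B'}\vd D_\alpha^2 = |\vd G|^2 + |\vd r|^2.
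\end{equation}
Each $D_\alpha$ is treated in a separate \emph{round} $\alpha$.

We first define the walls of the rounds, by induction on $\alpha$. They will be $5$-periodic, like those of the stages.
Let $\delta_\alpha > 0$ be the least distance between two distinct walls on the same axis, among the walls of all the stages and of the rounds before $\alpha$.
Let $h_\alpha \leq \frac12\delta_\alpha$ be the inverse of an integer.
For every $j \in \{1, \ldots, k\}$ and every word $e \in \{0, 1\}^{j-1}$, we choose a translate $Z_{\alpha, e}$ of $h_\alpha\bZ$,
whose points are declared walls on the $j$-th axis.
We choose these translates disjoint from each other and from all the earlier walls on this axis.
The components of $\bR \setminus Z_{\alpha, e}$ are given the \emph{parities} $0$ and $1$ alternately.

All these choices depend only on $n, m, q$. Indeed, $B'$ is determined by \eqref{eq:numbers} and does not involve $\omega$.
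We now fix $\omega \leq \frac15\delta_{B'+1}$ satisfying the requirements of Section~\ref{ssec:stages},
and define the zones of the rounds in the same way as those of the stages. All the zones on a given axis are then disjoint.

\begin{definition}
A \emph{brick} of round $\alpha$ and type $e = (e_1, \ldots, e_k) \in \{0, 1\}^k$ is a box $I_1 \times \dots \times I_k$ such that, for every $j$,
$I_j$ is a component of $\bR \setminus Z_{\alpha, (e_1, \ldots, e_{j-1})}$ of parity $e_j$.
\end{definition}

The bricks of one round are pairwise disjoint; for bricks of different types, this is seen at the first letter where the types differ.
Since $h_\alpha + 2\omega < \delta_\alpha$, we have the following property:
\begin{equation}
\label{eq:brick}
\begin{gathered}
\text{each side of a brick of round $\alpha$ meets at most one} \\
\text{of the zones of the stages and of the rounds before $\alpha$.}
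\end{gathered}
\end{equation}

Next, we cut $D_\alpha$ off near the boundaries of the bricks, one coordinate at a time.
We define smooth functions $s_{\alpha, e}$ on $\wt\Omega$, bounded by $a'$, for all the words $e$ of length at most $k$.
For the empty word, $s_{\alpha, \emptyset} := D_\alpha$.
Let $e$ have length $j - 1 < k$. We choose a smooth periodic function $\tau_{\alpha, e}(z_j) \in [0, 1]$,
equal to $1$ within distance $\frac12\omega$ from $Z_{\alpha, e}$ and to $0$ at distance at least $\omega$, and we set
\[
t_{\alpha, e} := a'(6\tau_{\alpha, e} - 3), \qquad \kappa_{\alpha, e} := \kappa^{a'}(s_{\alpha, e}, t_{\alpha, e}).
\]
For $i \in \{0, 1\}$, we let $s_{\alpha, ei}$ be equal to $\kappa_{\alpha, e}$ if $z_j$ lies in a component of $\bR \setminus Z_{\alpha, e}$ of parity $i$,
and to $0$ otherwise. It is smooth, because $\kappa_{\alpha, e}$ vanishes for $z_j$ near $Z_{\alpha, e}$. The waste of this operation is
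\[
\rho_{\alpha, e} := \Big(s_{\alpha, e} - \kappa_{\alpha, e},\ \Gamma^{a'}(s_{\alpha, e}, t_{\alpha, e}) - \big(3a'/\sqrt2, 0, 0\big)\Big): \wt\Omega \to \bR^4.
\]
Finally, we put
\[
s_\alpha := \sum_{e \in \{0, 1\}^k} s_{\alpha, e}, \qquad
\rho := \Big(\sum_{\alpha}\sum_{e \in \{0, 1\}^{j-1}}\rho_{\alpha, e}\Big)_{j=1}^k: \wt\Omega \to \bR^{4k}.
\]

\begin{lemma}
\label{lem:cut}
For $e \in \{0, 1\}^k$, the function $s_{\alpha, e}$ vanishes unless $z$ lies in a brick of round $\alpha$ and type $e$,
at distance at least $\frac12\omega$ from its boundary.
There are smooth functions $\chi_j^1: \bR \to [0, C\eps^2]$ such that
\begin{equation}
\label{eq:cut}
\sum_\alpha\vd s_\alpha^2 + |\vd\rho|^2 = |\vd G|^2 + |\vd r|^2 + \sum_{j=1}^k\chi_j^1(z_j)\,\vd z_j^2.
\end{equation}
Moreover, for the maximum norm on $\bR^{4k}$,
\begin{equation}
\label{eq:contraction}
|\rho|_\infty \leq 3\sqrt2\,a', \qquad |\rho(w, r) - \rho(w, r')|_\infty \leq \tfrac15|r - r'|_\infty.
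\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from the construction and from $\kappa^{a'}(0, t) = 0$.
By \eqref{eq:switch-1}, for every word $e$ of length less than $k$,
\[
\vd s_{\alpha, e}^2 + \tfrac12\vd t_{\alpha, e}^2 = \vd s_{\alpha, e0}^2 + \vd s_{\alpha, e1}^2 + |\vd\rho_{\alpha, e}|^2.
\]
We sum these identities over $\alpha$ and $e$.
The terms of the sum defining $s_\alpha$ have disjoint supports.
By \eqref{eq:switch-3}, $\rho_{\alpha, e}$ vanishes unless $z_j$ lies in a zone centred on $Z_{\alpha, e}$,
so the terms of each of the $k$ sums defining $\rho$ have disjoint supports too.
Using \eqref{eq:data}, we obtain \eqref{eq:cut} with $\chi_j^1 := \frac12\sum_\alpha\sum_{e \in \{0, 1\}^{j-1}}(t_{\alpha, e}')^2$.

For the same reason, it suffices to prove \eqref{eq:contraction} for each $\rho_{\alpha, e}$.
By \eqref{eq:switch-1}, this map is $1$-Lipschitz as a function of $s_{\alpha, e}$ and $2^{-1/2}$-Lipschitz as a function of $t_{\alpha, e}$.
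It vanishes for $t_{\alpha, e} = -3a'$, and $|t_{\alpha, e}| \leq 3a'$, which gives the first bound.
For fixed $w$, the number $s_{\alpha, e}$ is a $1$-Lipschitz function of $D_\alpha$, by \eqref{eq:switch-2},
and $D_\alpha$ either does not depend on $r$ or equals $\frac15r_i$. This gives the second bound.
\end{proof}

\subsection{Placing the functions in unused directions}

\begin{lemma}
\label{lem:place}
One can attach to every brick $I$ of every round a unit vector $\nu_I \in \{0\} \times \bR^{q-k}$ so that the following holds.
Let $\Phi_0 := y$, and let $\Phi_\alpha$ be equal to $\Phi_{\alpha-1} + s_\alpha\nu_I$ on $\wt\Omega(I)$ for each brick $I$ of round $\alpha$,
and to $\Phi_{\alpha-1}$ elsewhere. Then $\Phi_\alpha: \wt\Omega \to \bR^q$ is smooth and
\begin{equation}
\label{eq:place}
|\vd\Phi_\alpha|^2 = |\vd\Phi_{\alpha-1}|^2 + \vd s_\alpha^2.
\end{equation}
\end{lemma}

\begin{proof}
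Smoothness follows from the first claim of Lemma~\ref{lem:cut}.
Suppose that the vectors are chosen for the rounds before $\alpha$, and let $I$ be a brick of round $\alpha$.
By \eqref{eq:brick}, $I$ is narrow. If its sides meet $l$ zones of the stages, then they meet at most $k - l$ zones of the earlier rounds.

Let $\cV$ be the space of functions on $\wt\Omega(I)$ spanned by the constants and by the components of $y$, $G$ and $r$.
It contains all the functions $D_{\alpha'}$, and $\dim\cV \leq m + 1 + 5l + 4k$ by Proposition~\ref{prop:decomposition}.
For each $\alpha' < \alpha$, we go through the words $e$ of length $j - 1 < k$, by increasing length.
If $I_j$ meets a zone centred on $Z_{\alpha', e}$, we add $s_{\alpha', e0}$ and $s_{\alpha', e1}$ to $\cV$.
Otherwise, $t_{\alpha', e} = -3a'$ on $I_j$ and $I_j$ lies in one component of $\bR \setminus Z_{\alpha', e}$,
so on $\wt\Omega(I)$ one of these two functions equals $s_{\alpha', e}$ and the other one vanishes.
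In the end, $\cV$ contains all the $s_{\alpha', e}$ with $\alpha' < \alpha$, and
\[
\dim\cV \leq m + 1 + 5l + 4k + 2(k - l) \leq m + 9k + 1.
\]

Each $I_j$ contains at most one wall of the earlier rounds, so $I$ meets at most one brick of each type in each of these rounds.
Therefore, on $\wt\Omega(I)$, the map $\Phi_{\alpha-1} - y$ is a sum of functions $s_{\alpha', e}$ multiplied by constant vectors,
and all the components of $\Phi_{\alpha-1}$ belong to $\cV$.
Since $\cV$ contains the constants, $\Phi_{\alpha-1}(\wt\Omega(I))$ lies in an affine subspace of $\bR^q$ of dimension at most $m + 9k$.
By \eqref{eq:q}, we have $q - k > m + 9k$, so there is a unit vector $\nu_I \in \{0\} \times \bR^{q-k}$ orthogonal to the direction of this subspace.
It is orthogonal to the image of $\vd\Phi_{\alpha-1}$ on $\wt\Omega(I)$, which gives \eqref{eq:place}.
\end{proof}

Let $\Phi := \Phi_{B'}$ and $\chi_j := \chi_j^0 + \chi_j^1$.
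Combining \eqref{eq:decomposition}, \eqref{eq:cut} and \eqref{eq:place}, we arrive at
\begin{equation}
\label{eq:final}
|\vd\Phi|^2 + |\vd\rho|^2 = g + |\vd r|^2 + \sum_{j=1}^k\chi_j(z_j)\,\vd z_j^2, \qquad \pi\Phi = \pi y \qquad \text{on } \wt\Omega.
\end{equation}

\subsection{Elimination of the auxiliary variables}
\label{ssec:proof}

\begin{theorem}
\label{thm:main}
Let $M$ and $q$ be as in Theorem~\ref{thm:1}. For every smooth strictly short map $u: M \to \bR^q$ and every $\delta > 0$,
there exists a smooth isometric embedding $\phi: M \to \bR^q$ such that
\begin{equation}
\label{eq:main}
|\phi - u| \leq \delta, \qquad |\vd(\phi - u)|^2 \leq g - |\vd u|^2 + \delta g.
\end{equation}
\end{theorem}

\begin{proof}
By Whitney's theorem, after a perturbation which is arbitrarily small in $C^1$, we can assume that $\pi u$ is an embedding and $\pi^\perp u$ is an immersion.
We then carry out the construction above with a small $\eps$. In Steps 1--3 we work at the magnified scale.

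\noindent
\textbf{Step 1: The variables $z$.}
Fix $p \in M$. Since $\pi f = \pi u$, the bound \eqref{eq:decomposition-bounds} shows that $z \mapsto \pi y(p, z)$ is a contraction
of the closed ball of centre $\pi u(p)$ and radius $\frac12$. Let $z(p)$ be its fixed point.
By the Implicit Function Theorem, the map $z: M \to \bR^k$ is smooth.
Differentiating the identity $z(p) - \pi u(p) = \pi(y - f)(p, z(p))$, we get
\begin{equation}
\label{eq:dz}
\|\vd(z - \pi u)\| \leq C\eps.
\end{equation}
By \eqref{eq:colip}, it follows that $|z(p) - z(p')| \geq (C_0^{-1} - C\eps)\dist(p, p')$, so $z$ is injective.

\noindent
\textbf{Step 2: The variables $r$.}
By \eqref{eq:contraction}, the map $r \mapsto \rho(p, z(p), r)$ is a contraction of the cube $\{|r|_\infty \leq 3\sqrt2\,a'\}$,
which is contained in $(-5a', 5a')^{4k}$. Its fixed point $r(p)$ depends smoothly on $p$.
We pull back all our functions to $M$ by $p \mapsto (p, z(p), r(p))$, keeping the same letters.
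On $M$ we have $\rho = r$ and $\pi y = z$, so \eqref{eq:final} becomes
\begin{equation}
\label{eq:on-M}
|\vd\Phi|^2 = g + \sum_{j=1}^k\chi_j(z_j)\,\vd z_j^2, \qquad \pi\Phi = z.
\end{equation}

\noindent
\textbf{Step 3: The embedding.}
Recall that $0 \leq \chi_j \leq C\eps^2$. We set
\[
\psi_j(\tau) := \int_0^\tau\sqrt{1 - \chi_j}, \qquad \phi := \big(\psi_1(z_1), \ldots, \psi_k(z_k), \pi^\perp\Phi\big).
\]
By \eqref{eq:on-M}, $|\vd\phi|^2 = g$. The functions $\psi_j$ are strictly increasing and $z$ is injective, so $\phi$ is a smooth isometric embedding.

By \eqref{eq:decomposition-bounds} and \eqref{eq:dz}, we have $|y - f| + \|\vd(y - f)\| \leq C\eps$ on $M$.
Together with \eqref{eq:almost-2}, this gives $|\vd y|^2 \geq (1 - C\eps)g$. Hence \eqref{eq:place} and \eqref{eq:on-M} yield
\[
\sum_\alpha\vd s_\alpha^2 = |\vd\Phi|^2 - |\vd y|^2 \leq C\eps\, g \qquad \text{on } M.
\]
There are $B'$ rounds and $|s_\alpha| \leq a'$, so $|\Phi - y| \leq C\eps$ and $\|\vd(\Phi - y)\| \leq C\sqrt\eps$.
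Since $|\psi_j' - 1| \leq C\eps^2$ and $|z| \leq 1 + |u|$, we conclude that
\[
|\phi - f| \leq C\eps\big(1 + \sup|u|\big), \qquad \|\vd(\phi - f)\| \leq C\sqrt\eps.
\]

\noindent
\textbf{Step 4: Return to the original scale.}
We divide all the maps by $R$ and the metric by $R^2$.
The map $\phi$ remains an isometric embedding, and the last two bounds remain true because $R \geq 1$.
Their constants do not depend on $\eps$, so \eqref{eq:main} follows from \eqref{eq:almost-1} if $\eps$ is small enough.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Let $u$ be short and $0 < \lambda < 1$. By the usual regularisation in charts,
$\lambda u$ is a uniform limit of smooth strictly short maps
(if $\partial M \neq \emptyset$, one first composes with an embedding of $M$ into its interior which is $C^1$ close to the identity).
Letting $\lambda \to 1$, we deduce the first claim from Theorem~\ref{thm:main}.

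If $u$ is an isometric immersion of class $C^1$, the same procedure gives smooth strictly short maps $u_i$ converging to $u$ in $C^1$.
Then $g - |\vd u_i|^2 \to 0$ uniformly, and \eqref{eq:main} with $\delta = 1/i$ provides smooth isometric embeddings $\phi_i$
such that $\phi_i - u_i \to 0$ in $C^1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
The upper bound is Theorem~\ref{thm:1} with $m = \imm(M)$.
A constant map is short, so $\flex(M) \geq \imm(M)$ by definition, and $\flex(M) \geq 2n$ by Lemma~\ref{lem:lower} below.
\end{proof}

\begin{remark}
Let $u: M \to \bR^q$ be a Lipschitz map satisfying \eqref{eq:isom} almost everywhere, for instance a piecewise linear folding of a cube.
It is short, so under the assumptions of Theorem~\ref{thm:1} it is a uniform limit of smooth isometric embeddings $\phi_i$.
The differentials $\vd\phi_i$ converge weakly to $\vd u$ and have the same $L^2$ norm as $\vd u$.
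They are also uniformly bounded, hence the convergence is strong in every Sobolev space $W^{1, \ell}$ with $\ell < \infty$.
\end{remark}

\appendix

\section{The obstruction below dimension $2n$}
\label{sec:lower}

The following lemma is classical, see the references in Section~\ref{ssec:biblio}.
We include the argument in order to cover manifolds with boundary.

\begin{lemma}
\label{lem:lower}
There exists $\delta > 0$, depending on $(M, g)$, such that no smooth isometric immersion $\phi: M \to \bR^q$ with $q \leq 2n - 1$ satisfies $|\phi| \leq \delta$.
\end{lemma}

\begin{proof}
Let $\eta: M \to [0, 1]$ be a smooth function which vanishes on $\partial M$ and takes the value $1$.
Suppose that $|\phi| \leq \delta$, and let $\mathrm{II}$ be the second fundamental form of $\phi$.
The function $|\phi|^2 + 2\delta^2\eta$ attains its maximum at an interior point, where
\[
g + \phi \cdot \mathrm{II} + \delta^2\nabla^2\eta \leq 0.
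\]
If $\delta$ is small, we obtain $|\mathrm{II}(v, v)| \geq |v|^2/(2\delta)$ for all the tangent vectors $v$ at this point.

The normal space has dimension at most $n - 1$, and $n - 1$ quadratic forms on $\mathbb{C}^n$ always have a non-trivial common zero $v_1 + iv_2$.
This means that $\mathrm{II}(v_1, v_1) = \mathrm{II}(v_2, v_2)$ and $\mathrm{II}(v_1, v_2) = 0$.
By the lower bound above, both $v_1$ and $v_2$ are non-zero. The Gauss equation gives
\[
\mathrm{Riem}(v_1, v_2, v_2, v_1) = |\mathrm{II}(v_1, v_1)|\,|\mathrm{II}(v_2, v_2)| \geq \frac{|v_1|^2|v_2|^2}{4\delta^2},
\]
which is impossible for small $\delta$, because the curvature tensor of $M$ is bounded.
\end{proof}

\end{document}
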